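\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\ee}{\mathbf e}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{conj}[theo]{{\sc Conjecture}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{definition}[theo]{{\sc Definition}}

\title[The failure of Donaldson's stability conjecture]
{Smooth geodesic rays and the failure of Donaldson's stability conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Donaldson conjectured that a K\"ahler class contains no metric of constant
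scalar curvature exactly when the K-energy decreases along some geodesic ray
of K\"ahler metrics, and that such a ray then issues from every metric in the
class. We disprove both assertions. In every K\"ahler class there is a
$C^0$-open and dense set of potentials from which no such ray issues. We also
give a polarized threefold, with no holomorphic vector fields and no metric of
constant scalar curvature, on which the K-energy grows at least linearly along
every nontrivial ray. Both results apply to rays of class $C^2$.
\end{abstract}

\maketitle

\section{Introduction}

Geodesic rays in the space $\HH$ of K\"ahler metrics in a fixed class were
proposed by Donaldson as the counterpart of the one-parameter subgroups in the
Hilbert--Mumford criterion. He conjectured \cite[Conjecture/Question 12]{Do1}
that $\HH$ contains no constant scalar curvature K\"ahler (cscK) metric
precisely when the K-energy decreases along some ray in $\HH$, and that the
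initial point of this ray can then be prescribed. On Fano manifolds,
Clarke--Rubinstein \cite{CR} proved the analogues of both statements for Ricci
flow trajectories of infinite Calabi length. Our purpose is to show that
neither statement holds for the geodesic rays themselves.

The first main result says that the initial point can never be prescribed
arbitrarily. On every compact K\"ahler manifold, and in every K\"ahler class,
the K-energy has positive slope along all nontrivial rays in $\HH$ that issue
from a generic potential. Here generic means belonging to an open and dense set
in the uniform topology. We can even make the ratio of slope to speed as large
as we wish, however unstable the class may be.

The second main result says that moving the initial point does not repair the
conjecture. We exhibit a polarized threefold without holomorphic vector fields
that has no cscK metric, although the K-energy has positive slope along every
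nontrivial ray in $\HH$.

These results concern the conjecture as it was posed, for rays of K\"ahler
metrics. Its versions for weak rays, which run in a completion of $\HH$, are
theorems. Chen--Cheng \cite{CC} characterized the existence of cscK metrics by
finite energy rays. Darvas--Lu \cite{DL} did so by uniform stability along weak
rays with bounded Laplacian issuing from any one point. By recent work of
Trusiani \cite{Tr}, in the polarized case it suffices to test uniform stability
on the weak rays of test configurations, which are $C^{1,1}$ \cite{PS,CTW}. We
show that the theorems of Chen--Cheng and Darvas--Lu both become false if only
classical solutions of the geodesic equation are admitted.

Such a failure has been suspected (see the introduction of \cite{DL}), but to
our knowledge it had not been proved for any K\"ahler class. The known
irregularity theorems treat a geodesic with prescribed data: the two endpoints
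in the work of Lempert--Vivas \cite{LV} and Darvas \cite{Da}, or a toric test
configuration and an invariant initial metric in the work of Chen--Tang
\cite{CT} and Song--Zelditch \cite{SZ}. The conjecture leaves the direction of
the ray free, so all destabilizing directions have to be excluded at once.
Moreover, smooth rays do exist. Arezzo--Tian \cite{AT} constructed them from
degenerations with smooth central fiber.

Our obstruction is topological: the initial velocity of a ray in $\HH$ has
connected superlevel sets. It is related to Darvas' use of Morse theory
\cite{Da} and to the work of Ross--Witt Nystr\"om \cite{RW2}, who derived the
irregularity of solutions over the disc from changes of topology in the
Hele-Shaw flow.

Let $(M,J,\om)$ be a compact connected K\"ahler manifold of dimension $n$, and
let $V=\int_M\om^n$. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$,
normalize $\Ric\om$ to lie in $c_1(M)$, and let $\bar s$ be the average of its
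trace. We work with the space of potentials
$$
\HH_\om:=\{\vp\in C^\infty(M)\,:\,\om_\vp:=\om+dd^c\vp>0\}.
$$
If $\om_\vp=\frac{\sqrt{-1}}{2\pi}g_{i\bar\jmath}\,dz^i\wedge d\bar z^j$, the
geodesics of the Mabuchi metric are the solutions of
\begin{equation}\label{GeodEq}
\ddot\vp=g^{i\bar\jmath}\dot\vp_i\dot\vp_{\bar\jmath}.
\end{equation}
For a closed $(1,1)$-form $\chi$, put
$$
E(\vp):=\frac1{(n+1)V}\sum_{j=0}^n\int_M\vp\,\om_\vp^j\wedge\om^{n-j},\qquad
E^\chi(\vp):=\frac1V\sum_{j=0}^{n-1}\int_M\vp\,\chi\wedge\om_\vp^j\wedge\om^{n-1-j}.
$$
The K-energy is given by the Chen--Tian formula
\begin{equation}\label{KEq}
\KK(\vp)=\frac1V\int_M\log\frac{\om_\vp^n}{\om^n}\,\om_\vp^n
+\bar sE(\vp)-E^{\Ric\om}(\vp).
\end{equation}

Here is the plan of the paper. In \S\ref{RaySec} we state the conjecture,
collect the results on weak rays that we need, and prove the connectedness
property (Proposition \ref{ConnProp}). In \S\ref{WellSec} we perturb a given
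potential by many narrow wells, and estimate the Monge--Amp\`ere mass that they
impose on functions lying below it. These two ingredients give the first main
result (Theorem \ref{GenericThm}) in \S\ref{GenericSec}. In \S\ref{ThreefoldSec}
we introduce the threefold and show that it has only one destabilizing
direction (Proposition \ref{ClassProp}). In \S\ref{CounterSec} we show that no
ray in $\HH$ has that direction, which gives the second main result (Theorem
\ref{CounterThm}). The sharpness of the results, and some open problems, are
discussed in \S\ref{RemarkSec}.

\section{Classical and weak geodesic rays}\label{RaySec}

\subsection{The conjecture}
The statement at issue is the following (cf.\ \cite[\S6]{CR}).

\begin{conj}\label{DConj}{\rm(Donaldson \cite{Do1})}
These three conditions are equivalent.

{\rm(i)} The class $[\om]$ has no cscK representative.

{\rm(ii)} Along some geodesic ray in $\HH_\om$, the K-energy has negative
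derivative at all times.

{\rm(iii)} Every point of $\HH_\om$ is the initial point of such a ray.
\end{conj}

We allow somewhat less regular rays than the conjecture does.

\begin{definition}
A classical ray is a solution $\vp\in C^2(M\times[0,\infty))$ of
\eqref{GeodEq} with $\vp_0\in\HH_\om$ and $\om_{\vp_t}>0$ for all $t$. Its
slope and its speed are
$$
\KK\{\vp\}:=\lim_{t\to\infty}\frac{\KK(\vp_t)}t\in(-\infty,\infty],\qquad
\|\vp\|:=\frac1V\int_M\big(\max_M\dot\vp_0-\dot\vp_0\big)\,\om_{\vp_0}^n.
$$
It is trivial if $\|\vp\|=0$.
\end{definition}

The limit exists by the convexity of $\KK$, recalled next. A ray as in (ii) is
a nontrivial classical ray with $\KK\{\vp\}\le0$.

\subsection{Weak geodesics}\label{WeakSubsec}
Let $(\mathcal E^1,d_1)$ be the space of $\om$-plurisubharmonic ($\om$-psh)
functions of finite energy. For an $\om$-psh function $\psi$, let $\om_\psi^n$
be its non-pluripolar Monge--Amp\`ere measure, and put
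$m(\psi):=V^{-1}\int_M\om_\psi^n$. We use the following facts.

\smallskip
(a) Two points of $\mathcal E^1$ are joined by a weak geodesic, which depends
monotonically on the endpoints. Along it, $E$ is affine and $\KK$ is convex
\cite{BB,BDL1}. Classical rays are weak geodesics.

\smallskip
(b) A sequence in $\mathcal E^1$ on which $\sup_M$ and $E$ are bounded, and
$\KK$ is bounded above, has a $d_1$-convergent subsequence. Convergence in $d_1$
implies convergence in $L^1$ and convergence of $E$. Weak geodesics depend
$d_1$-continuously on their endpoints \cite{BBEGZ,BDL1}.

\smallskip
(c) If $\psi\le\psi'$, then $m(\psi)\le m(\psi')$ \cite{W2}. If $\psi\le0$, then
$\om_\psi^n$ and $\om^n$ have the same restriction to $\{\psi=0\}$ \cite{DT}.

\smallskip
(d) Let $\ell$ be a weak geodesic ray in $\mathcal E^1$ with $\ell_0=0$ and
$\sup_M\ell_t$ bounded. For $\tau<0$ the function
$\hat\ell_\tau:=\inf_{t\ge0}(\ell_t-t\tau)$ is $\om$-psh, and
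\begin{equation}\label{RWNEq}
-E(\ell_1)=\int_{-\infty}^0\big(1-m(\hat\ell_\tau)\big)\,d\tau
\end{equation}
(see \cite{RW1}, \cite[\S3]{DX}, \cite[\S3]{DZ}). In particular
$m(\hat\ell_\tau)>0$ for $\tau\ll0$. Since $\hat\ell_\tau$ is concave in $\tau$,
it follows from (c) that $m(\hat\ell_\tau)>0$ for all $\tau<0$.

\subsection{The initial velocity of a classical ray}
The velocity of a smooth geodesic changes by an isotopy \cite{Do1}. For
classical rays an approximate form of this is enough.

\begin{lem}\label{IsoLem}
Let $\vp$ be a classical ray, and let $T,\eps>0$. There is a smooth isotopy
$\{f_t\}_{t\in[0,T]}$ of $M$, with $f_0$ the identity, such that
$|\dot\vp_t\circ f_t-\dot\vp_0|\le\eps$. In particular, $\max_M\dot\vp_t$ and
$\min_M\dot\vp_t$ do not depend on $t$.
\end{lem}

\begin{proof}
Equation \eqref{GeodEq} reads $\ddot\vp_t+d\dot\vp_t(\xi_t)=0$, where the
continuous vector field $\xi_t$ is a constant multiple of the gradient of
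$\dot\vp_t$ with respect to $\om_{\vp_t}$. Let $f_t$ be the flow of a smooth
vector field that is uniformly close to $\xi$ on $M\times[0,T]$. If it is close
enough, then $|\frac d{dt}(\dot\vp_t\circ f_t)|\le\eps/T$.
\end{proof}

\begin{prop}\label{ConnProp}
If $\vp$ is a classical ray, then $\{\dot\vp_0>\tau\}$ is connected for every
$\tau<\max_M\dot\vp_0$.
\end{prop}

\begin{proof}
After adding a multiple of $t$ we have $\max\dot\vp_t=0$ for all $t$, and
$\tau<0$. Then $\vp_t$ is convex and nonincreasing in $t$, and it is constant in
$t$ at a maximum point of $\dot\vp_0$. So it decreases to an $\om$-psh function
$\psi\not\equiv-\infty$. By convexity $\dot\vp_t\ge(\psi-\vp_0)/t$. Hence the
increasing open sets $\{\dot\vp_t>\tau\}$ exhaust the complement of a closed
subset of $\{\psi=-\infty\}$. The complement of a closed polar set is connected.

Thus any two points $x,y\in\{\dot\vp_0>\tau\}$ are joined by a path $\gamma$ in
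$\{\dot\vp_T>\tau\}$, for some $T$. Choose $\eps>0$ such that $\dot\vp_0(x)$,
$\dot\vp_0(y)$ and $\min_\gamma\dot\vp_T$ all exceed $\tau+\eps$, and apply
Lemma \ref{IsoLem}. We have $\dot\vp_0\circ f_t^{-1}\ge\dot\vp_t-\eps$ and
$\dot\vp_t\ge\dot\vp_0$. Therefore the three paths $t\mapsto f_t^{-1}(x)$,
$f_T^{-1}\circ\gamma$ and $t\mapsto f_t^{-1}(y)$ lie in $\{\dot\vp_0>\tau\}$.
Together they join $x$ to $y$.
\end{proof}

\section{Potentials with many wells}\label{WellSec}

In this section we construct the initial points used in the first main result.
They have a large number of logarithmic wells of fixed depth. The estimate we
prove for them is a Monge--Amp\`ere version of the ``crushed ice'' effect of
linear potential theory \cite{RT}.

\subsection{The position of the wells}
Fix finitely many disjoint open sets $U_a\subset M$ whose union has full
measure, each relatively compact in a coordinate chart on which
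$\om=dd^c\phi_a\ge dd^c|z|^2$. For $k\in\mathbb N$ put $r=2^{-k}$, and consider
the dyadic cubes $Q$ of side $r$ whose closure lies in some $U_a$. In each of
them we will choose a point $p_Q$ of the concentric cube of side $r/2$. The open
balls $B_Q:=B(p_Q,r/4)$ of a given generation $k$ are then disjoint.

The centers of the cubes are not a good choice, because they line up along
complex hyperplanes. To describe a better one, let $\BB\subset\CC^n$ be the ball
about $0$ of volume $2^{-4n-1}$. For $T\in SL(n,\CC)$ put $\BB_T:=T^{-1}\BB$.
Call $Q$ \emph{$T$-isolated} if $p_Q+r\BB_T$ is disjoint from $p_{Q'}+r\BB_T$
for all other cubes $Q'$ of the same generation in the same chart. Fix a
countable dense set $\mathcal T\subset SL(n,\CC)$.

\begin{lem}\label{PointLem}
The points $p_Q$ can be chosen so that the following holds. Given
$T\in\mathcal T$ and a dyadic cube $Q_0\Subset U_a$, for all large $k$ at least
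a third of the subcubes of $Q_0$ of generation $k$ are $T$-isolated.
\end{lem}

\begin{proof}
Choose the points independently and uniformly. Given $p_Q$, the expected number
of other points of its generation in $p_Q+2r\BB_T$ is at most
$(2/r)^{2n}(2r)^{2n}2^{-4n-1}=\frac12$. So $Q$ is $T$-isolated with probability
at least $\frac12$. This event depends only on the cubes within distance $C_Tr$
of $Q$. Hence the proportion of $T$-isolated subcubes of $Q_0$ has variance
$O(r^{2n})$. By Chebyshev's inequality and the Borel--Cantelli lemma, the
conclusion holds almost surely for each of the countably many pairs $(T,Q_0)$.
\end{proof}

Fix such points. Let $\gamma:=c\,\zeta\log|z|^2$, where $0\le\zeta\le1$ is a
cut-off function with compact support in $\{|z|<1/4\}$ that equals $1$ near $0$.
Take $c>0$ so small that $dd^c\gamma\ge-\frac12dd^c|z|^2$. Given a depth
$\eta>0$, define
\begin{equation}\label{WellEq}
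w_k:=\max\Big\{r^2\gamma\Big(\frac{z-p_Q}r\Big),\,-\eta\Big\}
\ \text{ on each }B_Q,\qquad w_k:=0\ \text{ elsewhere}.
\end{equation}
This function is continuous, $-\eta\le w_k\le0$, and $\om_{w_k}\ge\frac12\om$.
For large $k$ it equals $-\eta$ on the balls
$$
B(p_Q,\rho),\qquad \rho:=r\exp\Big(-\frac{\eta}{2cr^2}\Big),
$$
which we call the \emph{cores}. Put
$$
\mathcal U_k:=\{u\in\HH_\om\,:\,\sup_M|u-w_k|<1/k\}.
$$
This set is open in the uniform topology, and it is nonempty by Richberg's
approximation theorem.

By Stokes' theorem, $\om_{w_k}^n$ and $\om^n$ give the same mass to each $B_Q$,
and they agree elsewhere. For smooth $f$ and $u\in\mathcal U_k$, integration by
parts gives $|\int f(\om_u^n-\om_{w_k}^n)|\le C_f/k$. Consequently
\begin{equation}\label{WeakEq}
\om_{u_k}^n\to\om^n\ \text{ weakly, whenever }u_k\in\mathcal U_k.
\end{equation}

\subsection{The mass imposed by the wells}
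A function that descends into every core must have a definite amount of Riesz
mass near each one. By Lemma \ref{PointLem}, this can be used for all unimodular
Hermitian Laplacians with the same constant.

\begin{prop}\label{WellProp}
Let $v_k$ be $\om$-psh functions with $-\eta\le v_k\le1$, such that
$v_k\le-\eta+1/k$ on the cores of generation $k$. If a subsequence converges in
$L^1$ to the $\om$-psh function $v$, then for some $c_0>0$,
$$
\om_v^n\ge c_0\,(1+v/\eta)^n\,\om^n.
$$
\end{prop}

\begin{proof}
We work in one $U_a$ and fix $T\in\mathcal T$. Let $\Delta_T$ be the Euclidean
Laplacian in the coordinates $Tz$, and let $\mu_k$ be the positive measure
$\Delta_T(v_k+\phi_a)$. Write $a_Q(s)$ for the mean of $v_k+\phi_a$ over
$p_Q+s\BB_T$. Since $v_k+\phi_a$ is psh, the ratio $s^{2-2n}\mu_k(p_Q+s\BB_T)$
is nondecreasing in $s$. Up to a dimensional constant, it is the derivative of
the spherical mean with respect to $\log s$. Therefore, for $0<s<r$,
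\begin{equation}\label{JensenEq}
a_Q(r)-a_Q(s)\le C_n\,r^{2-2n}\mu_k(p_Q+r\BB_T)\log(r/s).
\end{equation}
Take $s=\rho/C_T$, with $C_T\ge1$ chosen so that $p_Q+s\BB_T$ lies in the core.
For large $k$ we have $\log(r/s)\le\eta/(cr^2)$. If $\bar v_Q$ is the mean of
$v_k$ over $p_Q+r\BB_T$, the left-hand side of \eqref{JensenEq} is at least
$\bar v_Q+\eta-o(1)$. Thus, uniformly in $Q$,
\begin{equation}\label{OneWellEq}
\mu_k(p_Q+r\BB_T)\ge c_1r^{2n}\big(1+\bar v_Q/\eta-o(1)\big),
\end{equation}
where $c_1=c/C_n$ does not depend on $T$.

The step functions $\sum_Q\bar v_Q1_Q$ converge to $v$ in $L^1_{\rm loc}(U_a)$.
Indeed, the averaging operators involved are uniformly bounded on $L^1$, and
they tend to the identity on continuous functions. By Lemma \ref{PointLem},
every weak-$*$ limit of the indicator function of the union of the $T$-isolated
cubes is at least $\frac13$. The ellipsoids attached to these cubes are
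disjoint. So we may sum \eqref{OneWellEq} over them against a nonnegative test
function, and in the limit we obtain
$$
\Delta_T(v+\phi_a)\ge f:=\tfrac13c_1(1+v/\eta).
$$
By density this holds for every $T\in SL(n,\CC)$.

Let $\Phi_\delta$ and $f_\delta$ be the convolutions of $v+\phi_a$ and $f$ with
a radial mollifier. Then $\Delta_T\Phi_\delta\ge f_\delta$ for all $T$. Taking
the infimum over $T$ at each point gives
$4n\det(\Phi_{\delta,i\bar\jmath})^{1/n}\ge f_\delta$. Since $\Phi_\delta$
decreases to the bounded function $v+\phi_a$, the Bedford--Taylor convergence
theorem \cite{BT} yields the claim on $U_a$. The union of the $U_a$ has full
measure, so the claim holds on $M$.
\end{proof}

\section{Rays issuing from a generic metric}\label{GenericSec}

We can now prove the first main result. The idea is as follows. As $\tau$
increases, the set $\{\dot\vp_0>\tau\}$ recedes. The wells ought to be left
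behind as islands, but Proposition \ref{ConnProp} forbids this. So the mass that
they carry is missing from \eqref{RWNEq}. An upper bound on the slope gives
enough compactness to turn this loss into a contradiction.

\begin{theo}\label{GenericThm}
Let $(M,J,\om)$ be a compact K\"ahler manifold, and let $A>0$. There is a set
$\mathcal U\subset\HH_\om$, open and dense in the uniform topology, such that
every classical ray with $\vp_0\in\mathcal U$ satisfies
\begin{equation}\label{StableEq}
\KK\{\vp\}\ge A\|\vp\|.
\end{equation}
\end{theo}

\begin{proof}
We show that, for each $\eta>0$ and all large $k$, \eqref{StableEq} holds for
all classical rays issuing from $\mathcal U_k$. This suffices, because the
elements of $\mathcal U_k$ are within $\eta+1/k$ of $0$, and the reference form
$\om$ can be any K\"ahler form in the class.

Suppose instead that for infinitely many $k$ there is a classical ray $\vp^k$,
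with $u_k:=\vp^k_0\in\mathcal U_k$, that violates \eqref{StableEq}. By Lemma
\ref{IsoLem} a trivial ray has the form $\vp_0+bt$, so $\vp^k$ is nontrivial.
Write $H_k:=\dot\vp^k_0$. After adding a multiple of $t$ and rescaling time,
$$
\max_MH_k=0,\qquad\|\vp^k\|=1,\qquad\KK\{\vp^k\}<A.
$$
Then $E(\vp^k_t)=E(u_k)-t$. Also $\vp^k_t\le u_k$, with equality on $\{H_k=0\}$.

First we extract a limiting weak ray, in the manner of \cite{BBJ,CC}. Choose
$T_k\ge k$ with $\KK(\vp^k_{T_k})\le AT_k$. Let $\{\ell^k_t\}_{t\in[0,T_k]}$ be
the weak geodesic from $0$ to $\vp^k_{T_k}$. By \S\ref{WeakSubsec}(a),
\begin{equation}\label{CompareEq}
\vp^k_t-1/k\le\ell^k_t\le\vp^k_t+\eta+1/k,\qquad
\KK(\ell^k_t)\le At,\qquad E(\ell^k_t)\to-t.
\end{equation}
In particular $|\sup_M\ell^k_t|\le\eta+2/k$. We apply \S\ref{WeakSubsec}(b) at
integer times and pass to a diagonal subsequence. Then $\ell^k_t\to\ell_t$ in
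$d_1$ for every $t$, where $\ell$ is a weak geodesic ray with $\ell_0=0$,
$E(\ell_t)=-t$, and $\sup_M\ell_t$ bounded.

Next we select a level $\tau$. For $\tau<0$ put
$$
a_k(\tau):=\frac1V\int_{\{H_k>\tau\}}\om_{u_k}^n,\qquad
a(\tau):=\limsup_ka_k(\tau).
$$
We have $\int_{-\infty}^0(1-a_k)\,d\tau=\|\vp^k\|=1$. So Fatou's lemma and
\eqref{RWNEq} give
$$
\int_{-\infty}^0(1-a(\tau))\,d\tau\le1
=\int_{-\infty}^0\big(1-m(\hat\ell_\tau)\big)\,d\tau.
$$
Hence $a(\tau)<m(\hat\ell_\tau)$ cannot hold at every $\tau$ with
$m(\hat\ell_\tau)<1$. In view of \S\ref{WeakSubsec}(d), we can fix $\tau<0$ with
\begin{equation}\label{LevelEq}
0<m(\hat\ell_\tau)<1,\qquad m(\hat\ell_\tau)\le a(\tau).
\end{equation}

Let $O_k:=\{H_k>\tau\}$ and $\psi_k:=\inf_{t\ge0}(\vp^k_t-t\tau)$. By Kiselman's
minimum principle $\psi_k$ is $\om$-psh. It satisfies $\psi_k\le u_k$, and by
convexity in $t$ equality holds on $O_k$. In particular $\sup_M\psi_k$ is
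bounded. Along a further subsequence, $a_k(\tau)\to a(\tau)$ and $\psi_k$
converges in $L^1$ to an $\om$-psh function $\psi$. By \eqref{CompareEq},
\begin{equation}\label{BelowEq}
\psi\le\hat\ell_\tau\le0.
\end{equation}
Let $Z$ be the compact set $\{\psi=0\}$.

We claim that
\begin{equation}\label{ContactEq}
a(\tau)\le\frac1V\int_Z\om^n.
\end{equation}
Since $a(\tau)>0$, \eqref{WeakEq} shows that for large $k$ the set $O_k$ is not
contained in a single ball $B_Q$. By Proposition \ref{ConnProp} it is connected,
so it meets the boundary of every $B_Q$ that it meets. Thus each point of $O_k$
is within distance $O(r)$ of a point of $O_k$ where $w_k=0$. At such a point
$\psi_k=u_k\ge-1/k$. By Hartogs' lemma, $\limsup\psi_k(x_k)\le\psi(x)$ whenever
$x_k\to x$. Hence $O_k$ eventually lies in any given neighborhood of $Z$, and
\eqref{ContactEq} follows from \eqref{WeakEq}.

Finally, on the cores we have $\psi_k\le u_k\le-\eta+1/k$. So Proposition
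\ref{WellProp} applies to $v_k:=\max\{\psi_k,-\eta\}$, with limit
$v=\max\{\psi,-\eta\}$. The measures $\om_v^n$ and $\om_\psi^n$ agree on
$\{\psi>-\eta\}$. Combining this with \eqref{LevelEq}, \eqref{BelowEq} and
\S\ref{WeakSubsec}(c), we get
$$
a(\tau)\ge m(\hat\ell_\tau)\ge m(\psi)\ge\frac1V\int_Z\om^n
+\frac{c_0}V\int_{\{-\eta<\psi<0\}}(1+\psi/\eta)^n\,\om^n.
$$
By \eqref{ContactEq}, the set $\{-\eta<\psi<0\}$ has measure zero. So the
function $v\in W^{1,1}(M)$ takes only the values $0$ and $-\eta$ almost
everywhere, and it is therefore constant. Since $Z$ has positive measure,
$\psi\equiv0$. But then $m(\hat\ell_\tau)=1$, contrary to \eqref{LevelEq}.
\end{proof}

\begin{cor}
Condition {\rm(iii)} of Conjecture \ref{DConj} holds in no K\"ahler class.
Hence the conjecture fails in every K\"ahler class that contains no cscK metric.
\end{cor}

In particular, (ii) does not imply (iii). For example, on the blow-up of
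$\mathbb P^2$ at a point the Futaki invariant of $c_1$ is nonzero, and the orbit
of a toric metric under a suitable one-parameter group is a ray as in (ii).

\section{Destabilizing rays on a ruled threefold}\label{ThreefoldSec}

We turn to condition (ii). Our example is a free quotient of one of the
admissible ruled manifolds of Apostolov et al.\ \cite{ACGT}, in a class where
their extremal polynomial has a double root. Such roots are a known source of
borderline behavior; see \cite{ACGT}, and the discussion of Liu's fivefold in
\cite{TZ}. The work in this section is to determine all destabilizing rays on
the quotient, with no assumption of circle symmetry.

\subsection{The threefold}\label{ExampleSubsec}
Let $C$ be a connected unramified double cover of a curve of genus $70$, with
covering involution $\sigma$. Let $P$ be the pull-back to $C$ of a line bundle
of degree $8$. Thus $\deg K_C=276$ and $\deg P=16$. Let $P_1,P_2$ be the
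pull-backs of $P$ to $C\times C$, and put
$$
Y:=\mathbb P(P_1\oplus P_2),\qquad L:=\OO(2)\otimes P_1\otimes P_2,
$$
where $\OO(1)$ has direct image $P_1\oplus P_2$. The bundle $L$ is ample. Let
$s_-$ and $s_+$ be the tautological sections of $\OO(1)\otimes P_1^{-1}$ and
$\OO(1)\otimes P_2^{-1}$. Their zero divisors $D_-$ and $D_+$ are disjoint
sections of the ruling. Put $s:=s_-s_+$ and $D:=D_-+D_+$. If $F_1,F_2$ are
fibers of the two projections $Y\to C$, then numerically
\begin{equation}\label{AdjEq}
K_Y+D\equiv276\,(F_1+F_2).
\end{equation}

The automorphism $(q_1,q_2)\mapsto(\sigma q_2,q_1)$ generates a free action of
$\mathbb Z/4$ on $C\times C$, and it interchanges $P_1$ and $P_2$. It lifts to
an automorphism $\iota$ of $(Y,L)$ of order four that interchanges $D_-$ and
$D_+$. Our example is the smooth polarized threefold
$$
X:=Y/\langle\iota\rangle.
$$
We fix an $\iota$-invariant K\"ahler form $\om\in c_1(L)$, and identify
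potentials on $X$ with $\iota$-invariant potentials on $Y$. This identification
preserves \eqref{GeodEq} and \eqref{KEq}.

The space $R_k:=H^0(Y,L^k)$ is the direct sum, over $|j|\le k$, of
$$
R_{k,j}:=s_-^{k+j}s_+^{k-j}\,H^0(C,P^{2k+j})\otimes H^0(C,P^{2k-j}).
$$
Put $p(x):=4-x^2$. By Riemann--Roch,
$\dim R_{k,j}=256\big(k^2p(j/k)-\frac{69}2k\big)+O(1)$. Summing over $j$,
\begin{equation}\label{RREq}
\begin{aligned}
\dim R_k&=256\cdot\tfrac{22}3\,(k^3-9k^2)+O(k),\\
\textstyle\sum_j|j|\dim R_{k,j}&=256\cdot\tfrac72\,(k^4-9k^3)+O(k^2).
\end{aligned}
\end{equation}
The first line shows that $\bar s=-18$. Summing only over $|j|\le\eps k$ gives
\begin{equation}\label{SmallVolEq}
\big(L-(1-\eps)D\big)^3=1536\int_{-\eps}^\eps p\,dx,\qquad0<\eps\le1.
\end{equation}

\subsection{Filtrations and their rays}
We identify a normal ample test configuration for $(Y,L)$ with its filtration
$\FF=\{\FF^\lambda R_k\}$. Let $k$ be sufficiently divisible, and let $\{s_i\}$
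be a basis of $R_k$ adapted to $\FF$, with weights $\lambda_i$. From each point
of $\HH_\om$ there issues a unique weak geodesic ray of the form
\begin{equation}\label{FSEq}
\frac1k\log\sum_ie^{\lambda_it}|s_i|^2+O(1),
\end{equation}
which we call the ray of $\FF$ \cite{PS,BBJ}.

For a submanifold $Z\subset Y$ of dimension $l$, put
$$
E_Z(\vp):=\frac1{(l+1)!}\sum_{j=0}^l\int_Z\vp\,\om_\vp^j\wedge\om^{l-j}.
$$
Let $w(W)$ denote the sum of the weights of a filtered vector space $W$. By the
slope formula \cite{BHJ}, applied to the closure of $Z$ in the test
configuration, the slope of $E_Z$ along the ray of $\FF$ is
$$
\ee_Z(\FF):=\lim_kk^{-l-1}w\big(H^0(Z,L^k)\big),
$$
where $H^0(Z,L^k)$ carries the quotient filtration. If $F_i$ is a general fiber
and $\chi$ is a smooth form in its class, then $\ee_{F_i}(\FF)$ is also the slope
of $\frac V6E^\chi$. Indeed, on a smooth model dominating both the test
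configuration and $Y\times\mathbb P^1$, the total and strict transforms of
$F_i\times\mathbb P^1$ coincide, so the two slopes are the same intersection
number. From now on $F_1$ and $F_2$ are general.

Let $\FF_*$ be the filtration that gives $R_{k,j}$ the weight $-|j|$. It is the
ample model of the deformation to the normal cone of $D$, with parameter $1$.
Since $D_-$ and $D_+$ are disjoint, \eqref{FSEq} shows that its ray is
\begin{equation}\label{StarEq}
\vp^*_t=\log\big(|s|^2+e^{-t}\big)+O(1).
\end{equation}

\begin{lem}\label{NoCscKLem}
The manifold $X$ has no nonzero holomorphic vector fields, and $[\om]$ contains
no cscK metric.
\end{lem}

\begin{proof}
There are no vector fields on $C\times C$, and $(P_1\otimes P_2^{-1})^{\pm1}$
has no sections. So the vector fields on $Y$ are the multiples of the generator
of the fiberwise $\CC^*$-action, and $\iota$ reverses their sign.

By \eqref{RREq}, the Donaldson--Futaki invariant of $\FF_*$ is zero. Its central
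fiber is reducible, so it is not a product. Hence $(Y,L)$ is not K-polystable,
and $c_1(L)$ contains no cscK metric \cite{BDL2}. The same then holds on $X$.
\end{proof}

The next lemma bounds the slope of a ray below by the quantity
$$
N(\FF):=276\,(\ee_{F_1}+\ee_{F_2})-\ee_{D_-}-\ee_{D_+}-18\,\ee_Y.
$$

\begin{lem}\label{ApproxLem}
Let $\vp$ be an $\iota$-invariant classical ray on $Y$ with $\KK\{\vp\}<\infty$.
There is a decreasing sequence of $\iota$-invariant test configurations $\FF_m$
with the following properties. Their weights on $R_k$ are at least $-Ck$, with
$C$ independent of $m$. Their rays from $\vp_0$ lie above $\vp$. The numbers
$\ee_Y(\FF_m)$ tend to the slope of $E_Y$ along $\vp$. Finally,
$$
\frac V6\,\KK\{\vp\}\ge\limsup_mN(\FF_m).
$$
\end{lem}

\begin{proof}
By a theorem of Li \cite[Theorem 1.2]{Li}, a weak geodesic ray of finite slope
is maximal in the sense of \cite{BBJ}. That is, it is the limit of the rays of
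any sequence of test configurations whose non-Archimedean potentials decrease to
that of $\vp$. The slopes of $E$ and of $E^\chi$ converge along such a sequence,
where $\chi$ is the curvature form of any line bundle
\cite[Theorems 1.2 and 1.3]{Li}. Replacing each non-Archimedean potential by the
maximum of its four translates makes the sequence $\iota$-invariant. The bound
on the weights follows from $\vp_t\ge\vp_0-Ct$.

Let $\theta$ be the curvature form of the metric on $\OO(D)$. For $\eps>0$ the
function $|s|^{2\eps-2}$ is integrable. So Jensen's inequality and the
Poincar\'e--Lelong formula give
$$
\begin{aligned}
\int_Y\log\frac{\om_{\vp_t}^3}{\om^3}\,\om_{\vp_t}^3
&\ge-(1-\eps)\int_Y\log|s|^2\,\om_{\vp_t}^3-C_\eps\\
&=(1-\eps)\big(VE^\theta-6E_{D_-}-6E_{D_+}\big)(\vp_t)-C'_\eps.
\end{aligned}
$$
We insert this in \eqref{KEq}, take slopes, and let $\eps\to0$. It follows that
$\frac V6\KK\{\vp\}$ is at least the slope along $\vp$ of
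$$
\tfrac V6E^{\theta-\Ric\om}-E_{D_-}-E_{D_+}-18E_Y.
$$
The form $\theta-\Ric\om$ represents the class \eqref{AdjEq}. Hence the slopes
of the first and last terms are the limits of the corresponding terms of
$N(\FF_m)$. Since $E_{D_\pm}$ is monotone, its slope along $\vp$ is at most
$\ee_{D_\pm}(\FF_m)$.
\end{proof}

\subsection{The concave transform}
We estimate $N$ by means of Okounkov bodies. Fix a point $o\in C\times C$, and
let $z_1,z_2$ be local coordinates on the two factors, centered at $o$. For
$0\ne f\in R_k$, define $\nu(f):=(j,m_1,m_2)$ as follows. The index
$j=\ord_{D_-}f-k$ is the least one for which $f$ has a nonzero component in
$R_{k,j}$. The pair $(m_1,m_2)$ is the lexicographically least exponent in the
Taylor expansion of that component at $o$. For $\alpha=(j,m_1,m_2)$ put
$\alpha_k:=(j/k,m_1/16k,m_2/16k)$. These points fill out the polytope
$$
\Delta:=\{(x,y_1,y_2)\,:\,|x|\le1,\ 0\le y_1\le2+x,\ 0\le y_2\le2-x\},
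$$
whose slice at $x$ has area $p(x)$.

Given a test configuration $\FF$, let $G_k(\alpha)$ be the largest $\lambda$ such
that $\FF^\lambda R_k$ contains a section with $\nu=\alpha$. These numbers are
the weights of $\FF$ on $R_k$. By \cite{BC,W1} there is a bounded concave
function $G$ on $\Delta$, depending monotonically on $\FF$, such that
\begin{equation}\label{OkEq}
G_k(\alpha)\le kG(\alpha_k),\qquad
k^{-3}\sum_\alpha\big|G(\alpha_k)-G_k(\alpha)/k\big|\to0.
\end{equation}
We take $G$ upper semicontinuous. Since $\Delta$ is a polytope, $G$ is then
continuous. Its mean over the slice at $x$ is
$$
h(x):=\int_0^1\!\!\int_0^1G\big(x,b_1(2+x),b_2(2-x)\big)\,db_1\,db_2,
$$
and this formula shows that $h$ is continuous and concave on $[-1,1]$. Finally,
put
$$
I_1(G):=\iint\max_{y_1}G\,dy_2\,dx,\qquad I_2(G):=\iint\max_{y_2}G\,dy_1\,dx.
$$
Comparing a maximum with a mean gives
\begin{equation}\label{MaxMeanEq}
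I_1(G)\ge\int_{-1}^1(2-x)h\,dx,\qquad I_2(G)\ge\int_{-1}^1(2+x)h\,dx,
\end{equation}
and equality holds in both only if $G$ is a function of $x$ alone.

\begin{lem}\label{OkLem}
Let $\FF$ be $\iota$-invariant, and let $o$ be very general. Then
$$
\ee_Y=256\int_{-1}^1ph\,dx,\qquad
\ee_{D_+}=\ee_{D_-}\le768\,h(-1),
$$
$$
\ee_{F_1}=\ee_{F_2}\ge16\max\{I_1(G),I_2(G)\},
$$
and
\begin{equation}\label{DomEq}
\int_x^1p(y)\big(h(-y)-h(y)\big)\,dy\ge0\qquad\text{for }0\le x\le1.
\end{equation}
\end{lem}

\begin{proof}
The formula for $\ee_Y$ follows from \eqref{OkEq}, and the other two equalities
follow from the symmetry. The weights of the quotient $H^0(D_-,L^k)$ are the
numbers $G_k(\alpha)$ with $j=-k$. So \eqref{OkEq} gives
$\ee_{D_-}\le256\,p(-1)h(-1)=768\,h(-1)$.

For the bound on $\ee_{F_i}$ we first show that $G_k$ is nonincreasing in $m_1$
and in $m_2$. We differentiate with respect to the base point, as in \cite{EKL}.
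Let $W$ be a finite-dimensional space of sections of a line bundle on
$C\times C$. Near a general point $o$, the set of least exponents of elements of
$W$ does not depend on the point. If $\beta$ is one of these exponents, there is
then a holomorphic family $f_q\in W$, for $q$ near $o$, such that in a local
trivialization
$$
f_q(q+z)=z^\beta+\sum_{\beta'>\beta}c_{\beta'}(q)z^{\beta'}.
$$
Differentiating in $q_i$, we see that if $\beta_i>0$, then
$\partial f_q/\partial q_i\in W$ has leading term $-\beta_iz^\beta/z_i$. So the
set of least exponents is closed under lowering an entry. We apply this to the
countably many spaces $W$ formed by the components in $R_{k,j}$ of the sections
in $\FF^\lambda R_k$ with $\ord_{D_-}\ge k+j$. This gives the monotonicity.

Now take for $F_1$ the fiber $\{z_1=0\}$. Sections with distinct values
$\nu=(j,0,m_2)$ have linearly independent restrictions to $F_1$. For large $k$
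the number of these values is $\dim H^0(F_1,L^k)$. Therefore
$$
w\big(H^0(F_1,L^k)\big)\ge\sum_{j,m_2}G_k(j,0,m_2)
=\sum_{j,m_2}\max_{m_1}G_k(j,m_1,m_2).
$$
By \eqref{OkEq} and Fatou's lemma, $\ee_{F_1}\ge16I_1(G)$. The same argument
with the values $(j,m_1,0)$ gives $\ee_{F_2}\ge16I_2(G)$.

It remains to prove \eqref{DomEq}. Write $R_{\ge j}:=\bigoplus_{i\ge j}R_{k,i}$,
and similarly for other ranges of indices. The automorphism $\iota$ is a
filtered isomorphism from $R_{\ge j}$ to $R_{\le-j}$. The projection
$R_{\le-j}\to R_k/R_{>-j}$ is a bijection that does not decrease weights. Hence
$w(R_{\ge j})\le w(R_k/R_{>-j})$. The left-hand side is the sum of the
$G_k(\alpha)$ with first index at least $j$, and the right-hand side is the sum
of those with first index at most $-j$. Now let $j/k\to x$ and use \eqref{OkEq}.
\end{proof}

Define
$$
\Lambda(h):=\int_{-1}^1\Big(3x^2-\frac{23}4x-\frac12\Big)h\,dx-h(-1).
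$$
Since $552\cdot16\,(2-x)-18\cdot256\,p(x)=1536\,(3x^2-\frac{23}4x-\frac12)$,
Lemma \ref{OkLem} gives
\begin{equation}\label{NEq}
N(\FF)\ge1536\,\Lambda(h)+552\Big(\ee_{F_1}-16\int_{-1}^1(2-x)h\,dx\Big).
\end{equation}
The last term is nonnegative, by \eqref{MaxMeanEq} and the same lemma. The first
is handled by an integration by parts, as in the toric case \cite{Do3}.

\begin{lem}\label{OneVarLem}
Let $h$ be a continuous concave function on $[-1,1]$ that satisfies
\eqref{DomEq}. Then $\Lambda(h)\ge0$. Equality holds only if $h=b-c|x|$ with
$c\ge0$.
\end{lem}

\begin{proof}
Let $\Theta(x)\ge0$ denote the integral in \eqref{DomEq}, and put
$$
q(x):=\frac{\frac12+\frac{23}4x-3x^2}{4-x^2}.
$$
Then $q(0)=\frac18$ and $q'(x)=\frac{23}4(2+x)^{-2}>0$. We have
$$
\Lambda(h)=\Big(\int_{-1}^0(6x^2-1)h\,dx-h(-1)\Big)
+\int_0^1q(x)p(x)\big(h(-x)-h(x)\big)\,dx.
$$
Integrating by parts, twice in the first term and once in the second,
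$$
\Lambda(h)=\int_{(-1,0)}\tfrac12x^2(1-x^2)\,(-h'')
+q(0)\Theta(0)+\int_0^1q'\Theta\,dx,
$$
where $-h''$ is a positive measure. All three terms are nonnegative. If they
vanish, then $h$ is affine on $[-1,0]$ and $\Theta\equiv0$. The latter means
that $h$ is even, and concavity gives $c\ge0$.
\end{proof}

\subsection{The destabilizing direction}
We now combine the preceding lemmas.

\begin{prop}\label{ClassProp}
Let $\vp$ be an $\iota$-invariant classical ray on $Y$ with $\KK\{\vp\}\le0$,
and let $\vp^*$ be the ray of $\FF_*$ issuing from $\vp_0$. Then
$\vp_t=\vp^*_{ct}+bt$ for some $c\ge0$ and $b\in\mathbb R$.
\end{prop}

\begin{proof}
Take $\FF_m$ as in Lemma \ref{ApproxLem}, and a point $o$ that is very general
for all of them. Their concave transforms $G^{(m)}$ decrease to a bounded, upper
semicontinuous, concave function $G$ on $\Delta$. This function is continuous,
so the convergence is uniform by Dini's theorem. Let $h$ be the slice mean of
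$G$. It satisfies \eqref{DomEq}.

We have $\limsup N(\FF_m)\le0$, so both terms on the right-hand side of
\eqref{NEq} tend to zero. The first gives $\Lambda(h)=0$, hence $h=b-c|x|$. The
second gives
$$
16\max\{I_1(G),I_2(G)\}\le\lim_m\ee_{F_1}(\FF_m)=16\int_{-1}^1(2-x)h\,dx.
$$
Since $h$ is even, equality holds in both parts of \eqref{MaxMeanEq}. Thus
$G=b-c|x|$.

Given $\eps>0$, choose $m$ with $G^{(m)}\le G+\eps$. Let
$0\ne f\in\FF_m^\lambda R_k$, and put $l:=\min\{k,\ord_{D_-}f,\ord_{D_+}f\}$.
Applying \eqref{OkEq} to $f$ and to $\iota^*f$ gives
$\lambda\le k(b+\eps)-c(k-l)$. Since $|f|^2\le C|s|^{2l}$, it follows that
$$
e^{\lambda t}|f|^2\le Ce^{k(b+\eps)t}\big(|s|^2+e^{-ct}\big)^k.
$$
The ray of $\FF_m$ lies above $\vp$. So \eqref{FSEq} and \eqref{StarEq} give
$\vp_t\le\vp^*_{ct}+(b+\eps)t+C_\eps$. Both rays start at $\vp_0$. By
\S\ref{WeakSubsec}(a), we may therefore replace $C_\eps$ by $C_\eps t/T$ on
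$[0,T]$. Letting $T\to\infty$ and then $\eps\to0$, we obtain
$$
\vp_t\le\vp^*_{ct}+bt.
$$
Along both sides $E_Y$ is affine, with the same initial value and the same slope
$256\int ph\,dx$. Two ordered bounded potentials with the same energy are equal,
and this proves the proposition.
\end{proof}

\section{A class with no destabilizing classical ray}\label{CounterSec}

It remains to see that the ray $\vp^*$ is not classical for any choice of
initial metric. For a circle-invariant initial metric this is the toric
computation of \cite{CT,SZ}. In general we use Lemma \ref{IsoLem}. It shows that
the initial velocity would attain its maximum on a set separating $D_-$ from
$D_+$, and there is too little volume near the maximum for a $C^1$ function to
do so.

\begin{theo}\label{CounterThm}
The polarized threefold $X$ of \S\ref{ExampleSubsec} has no nonzero holomorphic
vector fields and no cscK metric in its class, yet every nontrivial classical
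ray satisfies $\KK\{\vp\}>0$. Thus condition {\rm(i)} of Conjecture \ref{DConj}
does not imply condition {\rm(ii)}.
\end{theo}

\begin{proof}
In view of Lemma \ref{NoCscKLem}, only the statement about rays has to be
proved. Suppose that $\vp$ is a nontrivial classical ray with $\KK\{\vp\}\le0$,
and lift it to $Y$. In Proposition \ref{ClassProp} we must have $c>0$. After
subtracting $bt$ and rescaling time,
\begin{equation}\label{AsymEq}
\vp_t=\log\big(|s|^2+e^{-t}\big)+O(1).
\end{equation}
Let $H:=\dot\vp_0$, a function of class $C^1$. Let $\Sigma:=\{|s_-|=|s_+|\}$.
This compact set is disjoint from $D$ and separates $D_-$ from $D_+$. By
\eqref{AsymEq} and convexity in $t$,
\begin{equation}\label{VelEq}
H\le0,\qquad\dot\vp_t\le-1\ \text{ on }D,\qquad
\dot\vp_t\ge-C/t\ \text{ on }\Sigma.
\end{equation}

We first bound the volume of $\{H>-\eps\}$ from above, for $0<\eps<1$. The
$\om$-psh function $\psi:=\inf_{t\ge0}(\vp_t+\eps t)$ equals $\vp_0$ on this open
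set. By \eqref{AsymEq}, $\psi-(1-\eps)\log|s|^2$ is bounded. Hence, by
\eqref{SmallVolEq},
\begin{equation}\label{UpperEq}
\int_{\{H>-\eps\}}\om_{\vp_0}^3\le\int_Y\om_\psi^3
=\big(L-(1-\eps)D\big)^3\le C\eps.
\end{equation}

Next we claim that every path from $D_-$ to $D_+$ meets $\{H=0\}$. Otherwise
there is a path $\gamma$ from some $x\in D_-$ to some $y\in D_+$ on which
$H\le-3\delta$, where $0<\delta\le\frac13$. By \eqref{VelEq} we can choose $T$
with $\dot\vp_T>-\delta$ on $\Sigma$. Let $f_t$ be the isotopy of Lemma
\ref{IsoLem}, with error $\delta$. Then $\dot\vp_T\le-2\delta$ on
$f_T\circ\gamma$. The path $t\mapsto f_T(f_t^{-1}(x))$ joins $f_T(x)$ to $x$, and
along it
$$
\dot\vp_T\le\dot\vp_t(x)+2\delta\le-\delta.
$$
The same holds for $y$. So $x$ and $y$ are joined by a path in
$\{\dot\vp_T\le-\delta\}$. This path must cross $\Sigma$, which is impossible.
The claim follows.

Trivialize the ruling over a small ball $U\subset C\times C$, with fiber
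coordinate $re^{\sqrt{-1}\vartheta}$ and with $D=\{r=0\}\cup\{r=\infty\}$. By the
claim, $H$ vanishes somewhere on each radial line. These zeros lie in a compact
set disjoint from $D$. They are maximum points of $H$, so $dH=0$ there. Since
$dH$ is uniformly continuous, for every $K>0$ and all small $\eps$ each radial
line contains an interval of length $K\eps$, about such a zero, on which
$H>-\eps$. By Fubini's theorem,
$$
\frac1\eps\int_{\{H>-\eps\}}\om_{\vp_0}^3\to\infty\qquad\text{as }\eps\to0.
$$
This contradicts \eqref{UpperEq}.
\end{proof}

\section{Remarks and open problems}\label{RemarkSec}

\subsection{The regularity threshold}
Neither theorem extends to weak rays of class $C^{1,1}$. The ray of a test
configuration is $C^{1,1}$ on bounded time intervals, whatever its initial point
in $\HH_\om$ \cite{CTW}. The K-energy is nonincreasing along it if the
Donaldson--Futaki invariant is nonpositive \cite[Theorem 1.7]{Li}. This applies
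to every K-unstable polarized manifold, and to the ray $\vp^*$ on $X$.

Our proofs use both the continuity of the second derivatives and the positivity
of $\om_{\vp_t}$. We do not know whether Theorem \ref{GenericThm} holds for weak
rays of class $C^2$ whose forms are allowed to degenerate at positive times.

\subsection{Finer topologies on $\HH_\om$}
The set $\mathcal U$ of Theorem \ref{GenericThm} cannot always be dense in the
$C^\infty$ topology. Suppose that a Hamiltonian holomorphic circle action has
nonzero Futaki invariant. The ray of the corresponding product configuration
that issues from $u$ is obtained from the Dirichlet problem over the disc whose
boundary values are the rotations of $u$. If $u$ is $C^\infty$-close to an
invariant potential, the solution is smooth and fiberwise K\"ahler by
Donaldson's openness theorem \cite{Do2}. One may ask for the finest topology in
which density persists.

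\subsection{Surfaces and Fano manifolds}
Theorem \ref{GenericThm} applies in particular to a Fano manifold without a
K\"ahler--Einstein metric. There the Ricci flow detects the instability from
every initial metric \cite{CR}, whereas no classical ray from a generic initial
metric does. The example of Theorem \ref{CounterThm} is not Fano, and its proof
uses the two fibrations $Y\to C$. It remains to decide whether (i) implies (ii)
on surfaces, and in the anticanonical class of a Fano manifold.

\end{document}
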